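# Global solutions of the Boltzmann equation with ternary collisions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global mild solutions, in the sense of DiPerna and Lions, of the space inhomogeneous binary-ternary Boltzmann equation. The initial datum is any density with finite mass, second moments and entropy, in the whole space or the torus. The hard-sphere model is included. Global existence was previously known near vacuum, near equilibrium and in the space homogeneous case. The obstacle for large data is that the ternary collision frequency is quadratic in the density, so the physical bounds do not make it integrable. We show that the collision terms are nevertheless weakly compact once a small set of characteristics is discarded. The proof combines the H-theorem, compensated integrability and an estimate of Kakeya type.

**Solutions globales de l'équation de Boltzmann avec collisions ternaires**

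*Résumé.* On construit des solutions globales de l'équation de Boltzmann binaire-ternaire inhomogène, pour toute donnée de masse, de moments d'ordre deux et d'entropie finis. Les termes de collision sont faiblement compacts en dehors d'un petit ensemble de caractéristiques.

**Mathematics Subject Classification:** 35Q20, 76P05, 82C40.

**Keywords:** Boltzmann equation, three-body collisions, large data, entropy production, compensated integrability, Kakeya estimate.

**Contents.** 1. Introduction and main results. 2. Approximate solutions and a priori bounds. 3. Localization of the collisions in the velocity variable. 4. Estimates along the characteristics. 5. Passing to the limit. Appendix: The kernels of the particle model.

## 1. Introduction and main results

Let $d\ge2$, let $\Omega$ be $\mathbb R^d$ or $\mathbb T^d$, and put $\mathcal O=\Omega\times\mathbb R^d$. In a gas whose particles collide in pairs and in triples, the density $f(t,x,v)\ge0$ obeys
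$$\partial_tf+v\cdot\nabla_xf=Q(f):=Q_2(f)+Q_3(f),\qquad f(0)=f_{in}.\tag{1.1}$$

We describe the two operators together. For $k\in\{2,3\}$ and $\mathbf v=(v_1,\dots,v_k)$, set
$$\bar v=\frac1k\sum v_i,\qquad r=r(\mathbf v)=\Big(\sum|v_i-\bar v|^2\Big)^{1/2}.$$
The $k$-tuples $\mathbf v'$ with the same momentum and energy as $\mathbf v$ form a sphere $S(\mathbf v)$ of radius $r$. Let $d\sigma$ be its uniform probability measure. The measure $d\sigma\,d\mathbf v$ is invariant under $\mathbf v\leftrightarrow\mathbf v'$. With $F=\prod f(v_i)$ and $F'=\prod f(v_i')$, we have $Q_k=Q_k^+-Q_k^-$, where
$$Q_k^+(v_1)=\int B_kF'\,d\sigma\,dv_2\cdots dv_k,\qquad Q_k^-(v_1)=\int B_kF\,d\sigma\,dv_2\cdots dv_k=f(v_1)\nu_k(v_1).\tag{1.2}$$
We write $Q^\pm=Q_2^\pm+Q_3^\pm$ and $\nu=\nu_2+\nu_3$.

The kernel $B_2\ge0$ is a function of the relative speed and the deflection angle. The kernel $B_3(\mathbf v,\mathbf v')\ge0$ is invariant under $\mathbf v\leftrightarrow\mathbf v'$ and under relabelling of the particles. We assume that, for some $0\le\gamma<2$ and $b\ge1$,
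$$\int B_3\,d\sigma\le b\,r^\gamma,\qquad\int\min(B_3,r^\gamma)\,d\sigma\ge\frac{r^\gamma}b,\qquad\int B_2\,d\sigma\le b\,(1+r^{1+\gamma/2}).\tag{1.3}$$
The choice $B_2=0$ is allowed. The appendix verifies (1.3) for the hard-sphere model of Ampatzoglou and Pavlović and for its power-law variants, in the symmetric form used in [4].

Let $\psi=1+|v|^2+|x|^2$, the last term being omitted on the torus. The initial datum satisfies
$$f_{in}\ge0,\qquad\int_{\mathcal O}f_{in}\,(\psi+|\log f_{in}|)\,dx\,dv<\infty.\tag{1.4}$$
The entropy production is described by
$$e_k(v_1)=\int B_k(F'-F)\log\frac{F'}F\,d\sigma\,dv_2\cdots dv_k,\qquad e=e_2+e_3,\qquad D(f)=\int\Big(\frac{e_2}4+\frac{e_3}6\Big)dv.$$

We identify $(x,v)\in\mathcal O$ with the characteristic, or *ray*, $t\mapsto(t,x+tv,v)$, and write $f^\sharp(t,x,v)=f(t,x+tv,v)$. As in [9], $f$ is a *mild solution* if, for almost every ray, both $Q^\pm(f)^\sharp$ belong to $L^1_{loc}([0,\infty))$ and
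$$f^\sharp(t)=f_{in}+\int_0^tQ(f)^\sharp\,ds\qquad\text{for all }t\ge0.\tag{1.5}$$
Sets of rays will be measured with $d\mu=\langle v\rangle^{-d}dx\,dv$, where $\langle v\rangle^2=1+|v|^2$.

**Theorem 1.1.** *Assume (1.3) and (1.4). Then (1.1) has a global mild solution $0\le f\in C([0,\infty);L^1(\mathcal O))$. It satisfies the continuity equation and conserves total mass and momentum. Its energy never exceeds the initial energy, and for every $t\ge0$,*
$$\int_{\mathcal O}f(t)\log f(t)+\int_0^t\!\!\int_\Omega D(f)\le\int_{\mathcal O}f_{in}\log f_{in}.\tag{1.6}$$
*Moreover, for every $T$ and all sufficiently large $\Lambda$,*
$$\mu\Big\{\sup_{t\le T}\langle v\rangle^df^\sharp>\Lambda\Big\}\le C_T\,\Lambda^{-1/(8d^2)}.\tag{1.7}$$

For the binary equation, global existence under (1.4) is the theorem of DiPerna and Lions [9, 10]. Their theory has been extended, for instance, to self-consistent fields [14], to reflecting walls [16] and to polyatomic mixtures [15]. In these works the collision frequency is linear in $f$, and it is locally integrable by the mass and energy bounds.

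The ternary and binary-ternary equations were derived from particle systems, for short times, by Ampatzoglou and Pavlović [1, 2]. Ampatzoglou, Gamba, Pavlović and Tasković proved global well-posedness near vacuum [3] and in the space homogeneous case [4]. Hu, Xiong and Xu treated data near equilibrium [12]. Homogeneous Maxwell models with multiple interactions appear in [6]. We know of no earlier global existence theorem for (1.1) with large inhomogeneous data.

The difficulty is that $\nu_3$ is of the order of $\rho^2$, where $\rho=\int f\,dv$, while the entropy only places $\rho$ in $L\log L$. Dividing the equation by $1+f$ does not remove this coefficient. The following compactness result takes the place of renormalization.

**Theorem 1.2.** *Let $(f_n)$ be the approximate solutions of Section 2, with gain and loss terms $Q_n^\pm$, and let $T>0$. There are constants $C_T,\Lambda_T$ and, for $\Lambda\ge\Lambda_T$, sets of rays $\mathcal G_n^\Lambda$, increasing with $\Lambda$, such that*
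$$\mu(\mathcal O\setminus\mathcal G_n^\Lambda)\le C_T\Lambda^{-1/(8d^2)},\qquad\langle v\rangle^df_n^\sharp\le\Lambda\ \text{ on }[0,T]\times\mathcal G_n^\Lambda.$$
*For fixed $\Lambda$, the sequences $\mathbf 1_{\mathcal G_n^\Lambda}(Q_n^\pm)^\sharp$ are weakly relatively compact in $L^1_{loc}([0,T]\times\mathcal O)$.*

The argument has four steps.

- At each point $(t,x)$, the entropy production controls the collision rate outside one ball of velocities. If it fails to control the total rate, then $f$ is spread over a fixed fraction of a slightly smaller ball, which we call the core.

- When there is a core, Serre's compensated integrability [17] gains a factor $\rho^{1/d}$. Serre proposed combining his estimate with the H-theorem. In one space dimension, such a combination was used by Cercignani [7].

- We compare the rays that meet the uncontrolled balls with the rays that meet the cores, on which $f$ is large. The comparison uses the $L^2$ method of Kaufman [13] and Córdoba [8]. It leads to a closed inequality for the distribution function of $\sup_t\langle v\rangle^df^\sharp$.

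- We pass to the limit outside the exceptional sets, then remove them by monotone convergence. Monotone limits of weakly convergent truncations are used by Lions [14]. Mischler [16] combines them with weak compactness outside sets of small measure.

We do not assert that $Q^\pm(f)/(1+f)$ is locally integrable in all variables, which is the additional property of renormalized solutions in [9]. Uniqueness, equality in the energy balance and collisions of four or more particles are not addressed.

Section 2 constructs the approximations. Section 3 contains the estimates at a fixed point of space-time. Theorem 1.2 is proved in Section 4, and Theorem 1.1 in Section 5.

## 2. Approximate solutions and a priori bounds

### 2.1. Elementary inequalities

Let $k=3$. Under $d\sigma$, the vector $v_i'-\bar v$ is $\sqrt{2/3}\,r$ times a $d$-dimensional projection of a uniform point of $\mathbb S^{2d-1}$. That projection has density $c(1-|y|^2)_+^{(d-2)/2}$. Hence
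$$\text{the law of }v_i'\text{ has density at most }Cr^{-d}\mathbf 1_{B(\bar v,r)}.\tag{2.1}$$
By duality, for $\Psi\ge0$ and almost every $v_1$,
$$\int\Psi(\mathbf v')\,d\sigma\,dv_2dv_3\le C\int r(\mathbf w)^{-d}\,\mathbf 1_{|v_1-\bar w|\le r(\mathbf w)}\Psi(\mathbf w)\,d\mathbf w.\tag{2.2}$$

For $K>1$ we have Arkeryd's inequality [5],
$$F\le KF'+\frac1{\log K}(F'-F)\log\frac{F'}F,\tag{2.3}$$
and the same with $F,F'$ exchanged. Also $4(\sqrt{F'}-\sqrt F)^2\le(F'-F)\log(F'/F)$. With the Cauchy-Schwarz inequality, these give the classical bounds
$$Q^+\le KQ^-+\frac e{\log K},\qquad|Q|\le\sqrt{e\,Q^-}+e.\tag{2.4}$$

### 2.2. The approximate problem

As in [9], we truncate the kernels and damp the collisions at high density. Let $Q^n$, $\nu^n$ and $D^n$ be associated with
$$B_k^n=\alpha_n\min(B_k,n),\qquad\alpha_n=(1+\rho/n)^{-2}.$$
Put $\Phi(r)=\alpha_n\min(r^\gamma,n)$. This function is nondecreasing and positive on $(0,\infty)$, and
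$$\begin{gathered}\Phi(2r)\le4\Phi(r),\qquad\Phi(r)\le r^\gamma,\\ \int B_3^n\,d\sigma\le b\Phi,\qquad\int\min(B_3^n,\Phi)\,d\sigma\ge\frac\Phi b,\qquad\int B_2^n\,d\sigma\le b(1+r\sqrt\Phi).\end{gathered}\tag{2.5}$$
For the last inequality, note that $r^\gamma>n$ implies $r\sqrt n\ge n$.

We take $f_{in}^n=\min(f_{in},n)+n^{-1}\exp(-\psi)$. These data converge to $f_{in}$ in $L^1(\psi\,dx\,dv)$, and their entropies converge.

**Lemma 2.1.** *The equation with operator $Q^n$ and datum $f_{in}^n$ has a global mild solution $f_n>0$, with $Q_n^\pm\in L^1((0,T)\times\mathcal O)$ for every $T$. It conserves mass and momentum locally and energy globally, and it satisfies the entropy identity. Uniformly in $n$,*
$$\sup_t\int_{\mathcal O}f_n^\sharp(\psi+|\log f_n^\sharp|)+\int_0^\infty\!\!\int_\Omega D^n(f_n)\le C.\tag{2.6}$$

*Proof of Lemma 2.1.* The map $Q^n$ is globally Lipschitz on the positive cone of $L^1$, and $\nu^n\le2n^3$.

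We also have $\|Q^{n,+}(f)\|_\infty\le C_n\|f\|_\infty$. For the binary part, reduce by symmetry to deflection angles at most $\pi/2$, bound $f(v_1')$ by $\|f\|_\infty$, and use the usual change of variables $v_2\mapsto v_2'$. For the ternary part, (2.2) gives
$$\int F'd\sigma\,dv_2dv_3\le C\sum_{s\in2^{\mathbb Z}}s^{-d}\min(\rho,s^d\|f\|_\infty)^3\le C\rho^2\|f\|_\infty.$$

Now apply Picard iteration to
$$\partial_tf^\sharp+2n^3f^\sharp=(Q^n(f)+2n^3f)^\sharp.$$
The iterates are nonnegative. On bounded time intervals they are bounded in $L^\infty$. They are also bounded in $L^1(\psi)$, because $v\mapsto\psi(x-tv,v)$ is a collision invariant.

The limit satisfies $f_n^\sharp\ge n^{-1}\exp(-2n^3t-\psi)$, so $|\log f_n^\sharp|\le C_{n,T}\psi$. All the integrals in the conservation laws and in the H-theorem therefore converge absolutely. Finally, (2.6) follows from the conservation of $\int f_n^\sharp\psi$ and from $s\log_-s\le s\psi+C\exp(-\psi/2)$. ∎

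### 2.3. Compensated integrability

**Theorem 2.2** (Serre [17, Theorem 2.3], after cut-off and mollification). *If $S\in L^1(\mathbb R^{1+d})$ takes values in the nonnegative symmetric matrices of size $1+d$, and its row-wise divergence is a finite measure, then*
$$\int(\det S)^{1/d}\le c_d\,\|\operatorname{Div}S\|_{\mathcal M}^{1+1/d}.$$

For a density $f(v)$, set
$$\mathbb A=\int(1,v)\otimes(1,v)f\,dv,\qquad\Delta=\det\mathbb A,\qquad\mathcal H(f)=\int f(\langle v\rangle^2+\log_+f)\,dv.$$
The tensor $\mathbb A$ of $f_n$ is divergence free. We apply Theorem 2.2 to $\mathbf 1_{(0,T)}\mathbb A$. On the torus, we first extend it periodically and multiply by a cut-off in $x$. Together with (2.6), this gives
$$\int_0^T\!\!\int_\Omega h\le C_T,\qquad h:=D^n(f_n)+\Delta(f_n)^{1/d}+\mathcal H(f_n).\tag{2.7}$$

## 3. Localization of the collisions in the velocity variable

In this section $f=f(v)\ge0$ satisfies $0<\mathcal H(f)<\infty$. The kernels satisfy (2.5), and we drop the index $n$. Constants depend only on $d$, $b$ and the exponent $p$ introduced below.

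The first lemma expresses that the outgoing velocities can avoid any set of small measure.

**Lemma 3.1.** *There is $c_0>0$ with the following property. Let $s>0$, let $Z\subset\mathbb R^d$ satisfy $|Z|\le c_0s^d$, and let $\mathcal T$ be a set of triples with $r\ge s$. Suppose that $\mathcal T'$ contains $S(\mathbf v)\cap(Z^c)^3$ for every $\mathbf v\in\mathcal T$. Then*
$$\int_{\mathcal T}\Phi(r)F\le CD+C\int_{\mathcal T'}\Phi(r)F.\tag{3.1}$$
*Moreover, for $K>1$ and almost every $v_1$,*
$$\int\mathbf 1_{\mathcal T}\Phi(r)F\,dv_2dv_3\le\frac{Ce(v_1)}{\log K}+CKs^{-d}\int_{\mathcal T'}\Phi(r)F.\tag{3.2}$$

*Proof of Lemma 3.1.* Let $\mathbf v\in\mathcal T$. By (2.1), for small $c_0$ the probability that some $v_i'$ lies in $Z$ is at most $1/(2b)$. Hence (2.5) gives
$$\Phi(r)\le2b\int\min(B_3,\Phi)\,\mathbf 1_{\mathcal T'}(\mathbf v')\,d\sigma.$$
Multiplying by $F$ and using (2.3), we obtain
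$$\mathbf 1_{\mathcal T}\Phi F\le\frac{2b}{\log K}\int B_3(F'-F)\log\frac{F'}F\,d\sigma+2bK\int\big(\mathbf 1_{\mathcal T'\cap\{r\ge s\}}\Phi F\big)(\mathbf v')\,d\sigma.$$
Integration in $\mathbf v$, with $K=2$, gives (3.1). Integration in $v_2,v_3$, with (2.2), gives (3.2). ∎

**Proposition 3.2.** *Fix $p\ge1$. One can associate with $f$, measurably, a centre $u\in\mathbb R^d$ and a radius $\delta\in2^{\mathbb Z}$ such that the following holds with $\Gamma=\rho^3\Phi(\delta)$.*

*(i) $\nu_3(v)\le C\big(\rho^2\Phi(\delta+|v-u|)+D/\rho\big)$.*

*(ii) $\int Q_3^-\le C(D+\Gamma)$, and for $L\ge1$,*
$$\int_{|v-u|>L\delta}Q_3^-\le C(D+L^{-p}\Gamma).$$

*(iii) If $\rho\ge2$ and $L\ge2$, then for every $R$,*
$$\int_{|v|\le R,\ |v-u|>L\delta}\min(f,1)\,\nu_3\le\frac{C_R}{\log\rho}(D+L^{-p}\Gamma).$$

*(iv) There is $C_1\ge1$ such that, if $\Gamma\ge C_1D$, the core*
$$W=\{w\in B(u,C\delta):f(w)\ge c\rho\delta^{-d}\}$$
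*satisfies $|W|\ge c\delta^d$, and $\Delta^{1/d}\ge c\rho^{1+1/d}\delta^2$.*

*Proof of Proposition 3.2.* Let $\eta\in(0,1/2)$, to be fixed in Step 1. Let $\delta$ be the smallest power of $2$ such that some ball of radius $\delta$ with rational centre has mass at least $(1-\eta)\rho$. Let $u$ be the first such centre in a fixed enumeration. Every ball of radius $\delta/4$ then has mass less than $(1-\eta)\rho$. Define
$$m(s)=\int_{|v-u|>s}f,\qquad\tau(s)=\rho^2\int_{|v-u|>s}f\,\Phi(|v-u|)<\infty.$$

*Step 1. The tail.* For $s\ge2\delta$, consider
$$\mathcal T_s=\{|v_1-u|>s,\ v_2,v_3\in B(u,\delta)\}.$$
On this set $r\ge|v_1-v_2|/\sqrt2\ge|v_1-u|/3$. Fix $\lambda\in(0,1/2]$, depending only on $d$ and $b$, such that $Z=\overline B(u,\lambda s)$ has measure at most $c_0(s/3)^d$.

For any triple, $\Phi(r)\le4\sum_i\Phi(|v_i-u|)$. Therefore
$$\int_{(Z^c)^3}\Phi F\le12\,\rho^{-2}m(\lambda s)^2\,\tau(\lambda s).\tag{3.3}$$
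For $s\ge\delta/\lambda$ we have $m(\lambda s)\le\eta\rho$, and (3.1) yields
$$\tau(s)\le CD+C\eta^2\tau(\lambda s),$$
with $C$ independent of $\eta$. We fix $\eta$ so that $C\eta^2\le\lambda^p$.

Taking $s=\delta/\lambda$, we find $\tau(0)\le C\Gamma+\tau(\delta/\lambda)\le C(\Gamma+D)+\tau(0)/2$. Iterating the recursion then gives
$$\tau(0)\le C(D+\Gamma),\qquad\tau(L\delta)\le C(D+L^{-p}\Gamma)\quad\text{for all }L>0.\tag{3.4}$$
Since $\nu_3(v)\le C(\rho^2\Phi(|v-u|)+\tau(0)/\rho)$, assertions (i) and (ii) follow.

*Step 2. Proof of (iii).* Let $s<|v-u|\le2s$, where $s=2^\ell L\delta$ and $\ell\ge0$. We have $m(\lambda s)\le C\tau(\lambda s)/(\rho^2\Phi(s))$. Apply (3.2) to $\mathcal T_s$ with $K=\rho$, and use (3.3):
$$f(v)\rho^2\Phi(s)\le\frac{Ce(v)}{\log\rho}+\frac{C\,\tau(\lambda s)^3}{s^d\rho^5\Phi(s)^2}.$$
We also have $\min(f,1)\rho^2\Phi(s)\le\rho^2\Phi(s)$. Using $\min(X,Y)\le X^{2/3}Y^{1/3}$, we get
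$$\min(f(v),1)\,\rho^2\Phi(s)\le\frac{Ce(v)}{\log\rho}+C\rho^{-1/3}|v-u|^{-d/3}\,\tau(\lambda L\delta).$$
The integral of $|v-u|^{-d/3}$ over $|v|\le R$ is bounded independently of $u$. Thus (iii) follows from (i) and (3.4).

*Step 3. The core.* Suppose that $\Gamma\ge C_1D$. For $L\ge1$, (3.4) gives $m(L\delta)\le C\rho(C_1^{-1}+L^{-p})$. Fix $L_0$ and take $C_1$ large, so that $m(L_0\delta)\le\eta\rho/2$. Consider
$$\mathcal T=\{v_1,v_3\in B(u,\delta),\ v_2\in B(u,L_0\delta),\ |v_2-v_1|\ge\delta/4\}.$$
For each $v_1$, the admissible $v_2$ carry mass at least $\eta\rho/2$. So $\int_{\mathcal T}F\ge\eta\rho^3/8$. On $\mathcal T$ we have $r\ge\delta/6$. All outgoing velocities lie in $B=B(u,2L_0\delta)$, because $\sum|v_i-u|^2$ is conserved.

The set $Z=\{f>c_0^{-1}6^d\rho\delta^{-d}\}$ has measure at most $c_0(\delta/6)^d$. Applying (3.1) with $\mathcal T'=(B\setminus Z)^3$ gives
$$c\,\Gamma\le CD+C\Phi(\delta)\Big(\int_{B\setminus Z}f\Big)^3.$$
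For $C_1$ large, it follows that $\int_{B\setminus Z}f\ge c\rho$. Since $f\le C\rho\delta^{-d}$ on $B\setminus Z$ and $|B|\le C\delta^d$, the bound on $|W|$ follows.

Finally, $W'=(W-u)/\delta$ has measure at least $c$ and lies in a fixed ball. Hence $\int_{W'}(1,y)\otimes(1,y)\,dy\ge c\,\mathrm{Id}$. The quantity $\Delta$ is monotone in $f$ and invariant under translations in $v$, so $\Delta\ge c\rho^{d+1}\delta^{2d}$. ∎

The binary collisions are dominated by the ternary ones, up to a remainder that will be harmless.

**Lemma 3.3.** *We have $Q_2^-\le C(Q_3^-+P)$, where*
$$P(v)=f(v)\Big(\rho+\frac1\rho\int f(w)|v-w|^2dw\Big).$$
*For $\Lambda\ge1$,*
$$\int P\,\mathbf 1_{\langle v\rangle^df\le\Lambda}\,dv\le C\Lambda\,\mathcal H(f).$$

*Proof of Lemma 3.3.* We have $r\sqrt\Phi\le\rho\Phi+r^2/\rho$. Since $r(v_1,v_2)\le r(v_1,v_2,v_3)$, we also have $\rho\int\Phi(r(v_1,v_2))f(v_2)\,dv_2\le b\,\nu_3(v_1)$. This proves the first claim.

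The second term of $P$ has integral at most $4\int f|v|^2$. For the first term, split the integral at $|v|=1+\sqrt\rho$:
$$\rho\int\min(f,\Lambda\langle v\rangle^{-d})\,dv\le C\Lambda\rho\log(2+\rho)+\int f|v|^2.$$
Jensen's inequality with respect to $\exp(-\pi|v|^2)dv$ gives $\rho\log\rho\le\int f\log f+\pi\int f|v|^2$. Hence $\rho\log(2+\rho)\le C\mathcal H(f)$. ∎

## 4. Estimates along the characteristics

### 4.1. A geometric lemma

Suppose that a family of rays passes through each point of a set $E$ in many directions. The lemma says that this family controls the shadow of $E$ in every nearby direction.

**Lemma 4.1.** *Let $E\subset[0,T]\times\Omega$ be measurable, let $V\subset\mathbb R^d$ be a ball, and let $\mathcal S\subset\Omega\times V$ be a measurable set of rays. Assume that, for almost every $(t,y)\in E$,*
$$|\{w\in V:(y-tw,w)\in\mathcal S\}|\ge\theta|V|.$$
*Then, for every $v\in V$ and $t_0>0$,*
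$$\Big|\Big\{x:\int_0^T\mathbf 1_E(t,x+tv)\,dt\ge t_0\Big\}\Big|\le C_d\,\theta^{-2}\log\Big(2+\frac T{t_0}\Big)\frac{|\mathcal S|}{|V|}.$$

*Proof of Lemma 4.1.* By a Galilean transformation we may assume $v=0$. Then $V\subset B(0,2R)$, where $R$ is the radius of $V$. Let $J$ be a subset of finite measure of the set to be estimated. Put
$$\xi(t,x)=\frac{\mathbf 1_J(x)\mathbf 1_E(t,x)}{\int\mathbf 1_E(s,x)\,ds},\qquad X\xi(x,w)=\int\xi(t,x+tw)\,dt,$$
with $\xi=0$ for $x\notin J$. Then $\xi\le1/t_0$ and $\int\xi\,dt=\mathbf 1_J$. By assumption,
$$\int_{\mathcal S}X\xi\ge\theta|V||J|.$$
On the other hand,
$$\int_{\Omega\times V}(X\xi)^2=\int\xi(t,y)\Big(\int_{-T}^T\!\int_V\xi(t+s,y+sw)\,dw\,ds\Big)dt\,dy.$$
The range $|s|\le t_0$ contributes at most $2|V|$ to the bracket. A range $\ell\le|s|\le2\ell$ contributes at most
$$\ell^{-d}\int_{|y'|\le4R\ell}\int\xi(t+s,y+y')\,ds\,dy'\le4^d|V|.$$
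On the torus, $\xi$ is extended periodically in this formula. Summing over dyadic ranges gives
$$\int(X\xi)^2\le C\log(2+T/t_0)\,|V||J|.$$
The Cauchy-Schwarz inequality on $\mathcal S$ now bounds $|J|$ as claimed. ∎

### 4.2. The dense regions

Fix $T$ and $n$, and write $f=f_n$, $g=\langle v\rangle^df$ and $z=(t,x)$. Constants may depend on $T$ but not on $n$. Set
$$\kappa=\frac1{4d^2},\qquad a=1+\frac1{2d},\qquad\varepsilon=\frac\kappa{12d^2},\qquad p=\frac2\varepsilon.$$
We apply Proposition 3.2 at each $z$. With $h$ as in (2.7), define
$$E=\{z:\rho>1,\ \Gamma>C_1h\},\qquad U=1+|u|+\delta,\qquad G=\rho\,(U/\delta)^d\ge\rho.$$

Outside $E$ we have
$$\int Q_3^-dv\le Ch.\tag{4.1}$$
This follows from (ii) when $\rho>1$, and directly from (2.5) when $\rho\le1$.

On $E$, assertion (iv) applies. Since $\Gamma\le\rho^3U^\gamma$,
$$\Gamma\le Ch\,\rho^{2-1/d}\delta^{-2}U^\gamma=Ch\,G^{2-1/d}(\delta/U)^{2d-3}U^{\gamma-2}\le Ch\,G^{2-1/d}U^{\gamma-2}.\tag{4.2}$$
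Because $\Gamma>C_1h$ and $\rho>1$, all the scales on $E$ are bounded by powers of $G$:
$$G^{-1/d}\le\delta\le U\le CG^q,\qquad q=\frac2{2-\gamma}.\tag{4.3}$$

Furthermore, for $z\in E$,
$$|\{w\in B(u,C\delta):g(z,w)\ge cG\}|\ge c\delta^d.\tag{4.4}$$
Indeed, if $U/\delta$ exceeds a large constant, then $\langle w\rangle\ge cU$ on the whole core. Otherwise the same bound holds once we remove from the core a ball centred at $0$ whose radius is a small multiple of $\delta$.

For $j\ge0$, let
$$E_j=E\cap\{2^j\le G<2^{j+1}\},\qquad L_j=2^{1+\varepsilon j},\qquad\mathcal B_j=\{(z,v):z\in E_j,\ |v-u|\le L_j\delta\}.$$
By (4.2), $L_j^{-p}\Gamma\le Ch$ on $E_j$. Assertion (ii) therefore gives
$$\int Q_3^-dv\le C2^{(2-1/d)j}h,\qquad\int_{|v-u|>L_j\delta}Q_3^-dv\le Ch\qquad\text{on }E_j.\tag{4.5}$$

By (i) and (4.3), we have $\nu_3\le C\rho^2L_j^2U^2\le C2^{Aj}$ on $\mathcal B_j$, where $A=4+2q$. Let $\mathcal R_j$ be the set of rays that spend a time at least $2^{-(A+1)j}$ in $\mathcal B_j$. Then
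$$\int_0^T(\nu_3\mathbf 1_{\mathcal B_j})^\sharp dt\le C2^{-j}\qquad\text{outside }\mathcal R_j.\tag{4.6}$$

Finally, set
$$\mathcal S_\Lambda=\Big\{\max_{t\le T}g^\sharp\ge\Lambda\Big\},\qquad N(\Lambda)=\mu(\mathcal S_\Lambda).$$

**Lemma 4.2.** *For every $j\ge0$, we have $\mu(\mathcal R_j)\le C\,2^{3d\varepsilon j}N(c2^j)$.*

*Proof of Lemma 4.2.* By (4.3), $\delta$ takes at most $C(1+j)$ values on $E_j$. For each of them, partition velocity space into cubes $I$ of side $\delta$ and centre $u_I$. Let $E_I$ be the part of $E_j$ where the radius equals $\delta$ and $u\in I$. For a large constant $C_2$, put
$$W_I=B(u_I,C_2\delta),\qquad V_I=B(u_I,C_2L_j\delta),\qquad\mathcal S_I=\mathcal S_{c2^j}\cap(\Omega\times W_I).$$

Then $\mathcal B_j\subset\bigcup_IE_I\times V_I$. A given velocity belongs to at most $C(1+j)L_j^d$ of the balls $V_I$. So for each ray $(x,v)\in\mathcal R_j$ there is an $I$ with $v\in V_I$ such that the line $(t,x+tv)$ spends a time at least
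$$t_0=c\,2^{-(A+1)j}(1+j)^{-1}L_j^{-d}$$
in $E_I$.

By (4.4), Lemma 4.1 applies to $E_I$, $V_I$ and $\mathcal S_I$ with $\theta=cL_j^{-d}$. Hence
$$\mu(\mathcal R_j)\le C(1+j)L_j^{2d}\sum_I\frac{|\mathcal S_I|}{|V_I|}\int_{V_I}\langle v\rangle^{-d}dv.$$

Let $R$ be the radius of $V_I$, and let $U_I=1+|u_I|+\delta$. If $1+|u_I|\ge2R$, then $\langle v\rangle\ge cU_I$ on $V_I$. Otherwise $U_I\le3R$ and $V_I\subset B(0,3R)$, so the average of $\langle v\rangle^{-d}$ over $V_I$ is at most $CR^{-d}\log(2+R)$. By (4.3), in both cases this average is at most $C(1+j)U_I^{-d}$.

On $W_I$ we have $U_I^{-d}\le C\langle w\rangle^{-d}$. The balls $W_I$ overlap at most $C(1+j)$ times. Therefore
$$\mu(\mathcal R_j)\le C(1+j)^2L_j^{2d}\sum_I\mu(\mathcal S_I)\le C(1+j)^3L_j^{2d}N(c2^j),$$
which implies the lemma. ∎

### 4.3. The compactness result

*Proof of Theorem 1.2.*

*Step 1. An inequality for $N$.* Let $\Lambda$ be large, and put $\mathcal B=\bigcup_{2^j\ge\Lambda^a}\mathcal B_j$. Define
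$$Y=P\,\mathbf 1_{g\le\Lambda}+Q_3^-\mathbf 1_{\mathcal B^c}.$$
Note that $a(2-1/d)=2-2\kappa$. Lemma 3.3, (4.1), (4.5) and (2.7) give
$$\int_0^T\!\!\int_{\mathcal O}Y\le C\Lambda^{2-2\kappa}.\tag{4.7}$$
On $\{g\le\Lambda\}$, (2.4) and Lemma 3.3 give
$$|Q|\le C\big(e+\sqrt{eY}+Q_3^-\mathbf 1_{\mathcal B}\big).$$

Consider a ray in $\mathcal S_\Lambda\setminus\bigcup_{2^j\ge\Lambda^a}\mathcal R_j$, and let $t_*$ be the first time at which $g^\sharp\ge\Lambda$. By (4.6),
$$\int_0^{t_*}(Q_3^-\mathbf 1_{\mathcal B})^\sharp dt\le C\Lambda^{1-a}\langle v\rangle^{-d}.$$
We integrate the equation up to $t_*$. For $\Lambda$ larger than some $\Lambda_0$, this last term can be absorbed, and we obtain
$$\Lambda\langle v\rangle^{-d}\le2f_{in}^n+C\int_0^T(e+\sqrt{eY})^\sharp dt.$$
Integrate over these rays with respect to $dx\,dv$. By (2.6), (4.7) and the Cauchy-Schwarz inequality, their $\mu$-measure is at most $C\Lambda^{-\kappa}$. Adding the rays estimated in Lemma 4.2, we get
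$$N(\Lambda)\le C\Lambda^{-\kappa}+C\sum_{2^j\ge\Lambda^a}2^{\kappa j/(4d)}N(c2^j)\qquad(\Lambda\ge\Lambda_0).\tag{4.8}$$

*Step 2. Solving the inequality.* Take $\Lambda_1\ge\max(\Lambda_0,1)$ with $c\Lambda_1^{a-1}\ge1$, and let
$$N_*=\sup_{\Lambda\ge\Lambda_1}\Lambda^\kappa N(\Lambda).$$
For each $n$ this number is finite, because $\Lambda N(\Lambda)\le\|f_{in}^n\|_{L^1}+\|Q_n^+\|_{L^1}$.

The number $a'=a(1-1/(4d))$ is greater than $1$, and (4.8) implies
$$N_*\le C+C\Lambda_1^{-(a'-1)\kappa}N_*.$$
Choosing $\Lambda_1$ large, independently of $n$, we obtain $N_*\le C$.

Now define
$$\mathcal G_n^\Lambda=\mathcal O\setminus\Big(\mathcal S_\Lambda\cup\bigcup_{2^j\ge\Lambda}\mathcal R_j\Big).$$
These sets increase with $\Lambda$, and $g^\sharp\le\Lambda$ on them. By Lemma 4.2, their complements have $\mu$-measure at most $C\Lambda^{-\kappa/2}$ for large $\Lambda$.

*Step 3. Equi-integrability.* Fix $\Lambda$ and $R$, and consider the rays of $\mathcal G_n^\Lambda$ with $|x|,|v|\le R$. On them $f\le\Lambda\min(f,1)$. Let $M\ge2\Lambda$. We have
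$$Q_2^-+Q_3^-\mathbf 1_{\rho\le M}\le C_{\Lambda,R,M}\int f(t,x,w)\langle w\rangle^{1+\gamma/2}dw.$$
The right-hand side is bounded in $L^1$ and equi-integrable, uniformly in $n$, by (2.6) and because $1+\gamma/2<2$.

It remains to estimate $Q_3^-\mathbf 1_{\rho>M}$. There are three regions.

- In $\mathcal B_j$, the condition $\rho>M$ forces $2^j>M/2\ge\Lambda$. By (4.6), the total contribution of these sets is at most $C_R\Lambda/M$.
- If $z\in E_j$ and $|v-u|>L_j\delta$, we use (iii) together with $L_j^{-p}\Gamma\le Ch$.
- If $z\notin E$, then $\Gamma\le C_1h$. We use (iii) with $L=2$, and (i) gives $\nu_3\le Ch/\rho$ for $|v-u|\le2\delta$.

By (2.7), the integral of $Q_3^-\mathbf 1_{\rho>M}$ along the rays considered is at most $C_R\Lambda/\log M$. Since $M$ is arbitrary, the loss terms are bounded in $L^1$ and equi-integrable. The first inequality in (2.4), with $K$ arbitrary, transfers this to the gain terms. The Dunford-Pettis theorem concludes the proof. ∎

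**Remark 4.3.** Steps 1 and 2 need a number $a>1$ with $a(2-1/d)<2$. Its existence comes from the gain $1/d$ in Theorem 2.2. For collisions of $k$ particles the corresponding exponent is $k-1-1/d$, so this argument stops at $k=3$.

## 5. Passing to the limit

We use two published compactness results.

- *Velocity averaging* [11, 9]. If $\phi_n$ and $(\partial_t+v\cdot\nabla_x)\phi_n$ are weakly relatively compact in $L^1_{loc}$, then $\int\phi_n\varphi\,dv$ is relatively compact in $L^1_{loc}$ for every $\varphi\in C_c^\infty(\mathbb R^d)$.
- *Regularity of the gain term* [14, Part I]. If $B_2$ is a smooth function of the relative speed and the deflection angle, compactly supported in $(0,\infty)\times(0,\pi)$, then $\|Q_2^+(\phi)\|_{H^{(d-1)/2}}\le C\|\phi\|_{L^1}\|\phi\|_{L^2}$.

**Lemma 5.1.** *Let $0\le\phi_n\rightharpoonup\phi$ in $L^1(\mathbb R^d)$, with $\mathcal H(\phi_n)$ bounded. Then*
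$$Q^{n,+}(\phi_n)\to Q^+(\phi)\ \text{ in }L^1,\qquad\nu^n(\phi_n)\to\nu(\phi)\ \text{ in }L^1_{loc},\qquad D(\phi)\le\liminf D^n(\phi_n).$$
*The same holds along any subsequence of indices.*

*Proof of Lemma 5.1.* We have $\alpha_n\to1$. For $k\le3$, the tensor powers $(\langle v\rangle^{1+\gamma/2}\phi_n)^{\otimes k}$ converge weakly in $L^1$. They are therefore tight and equi-integrable. By (1.3), the frequencies converge pointwise and are locally bounded.

The same compactness shows that truncating a kernel, or approximating a bounded kernel boundedly and almost everywhere, changes the gain terms by an error that is small in $L^1$, uniformly in $n$. We may thus work with fixed kernels. For fixed kernels, the gain terms converge weakly.

For $k=2$, we may assume that the kernel is smooth and compactly supported. Replacing $\phi_n$ by $\min(\phi_n,M)\mathbf 1_{|v|\le M}$ causes another uniformly small error. The regularity theorem then gives strong compactness.

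For $k=3$, (2.1) shows that
$$Q_3^+(\phi)=\int\mathcal K(\mathbf w)\,(\langle\cdot\rangle^\gamma\phi)^{\otimes3}(\mathbf w)\,d\mathbf w,$$
where $\mathcal K$ is a bounded measurable function with values in $L^1(\mathbb R^d)$. Such an operator maps weakly convergent sequences to strongly convergent ones, as one sees by approximating $\mathcal K$ with simple functions.

Finally, fix $m$. The pairs $(F_n,F_n')$ converge weakly in $L^1(\min(B_k,m)\,d\sigma\,d\mathbf v)$, and $(F'-F)\log(F'/F)$ is convex and lower semicontinuous in $(F,F')$. Letting $n\to\infty$, then $m\to\infty$, proves the last claim. ∎

*Proof of Theorem 1.1.* By (2.6), a subsequence of $(f_n)$ converges weakly to some $f$ in $L^1((0,T)\times\mathcal O)$ for every $T$. Fix $T$. We extract further subsequences without changing the notation. Let $\chi_n^\Lambda$ be the indicator of $\mathcal G_n^\Lambda$.

*Step 1. Convergence of the coefficients.* The function $\chi_n^\Lambda(x-tv,v)$ is constant along rays. By Theorem 1.2, velocity averaging applies to its product with $f_n$. By (2.6), the rest of $f_n$ tends to zero in $L^1_{loc}$ as $\Lambda\to\infty$, uniformly in $n$. The velocity averages of $f_n$ therefore converge strongly in $L^1_{loc}$. We may assume that they converge almost everywhere for a countable dense family of test functions.

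For almost every $z$, every subsequence along which $\mathcal H(f_n(z))$ is bounded then converges weakly in $L^1(\mathbb R^d)$ to $f(z)$. Lemma 5.1 applies to such subsequences. Since $|\{\mathcal H(f_n)>M\}|\le C/M$, we obtain
$$Q_n^+\to Q^+(f),\qquad\nu^n(f_n)\to\nu(f)\tag{5.1}$$
locally in measure, and almost everywhere after extraction. Both limits are finite almost everywhere.

Similarly, for every $\beta>0$ we have $D(f)\le\liminf(D^n(f_n)+\beta\mathcal H(f_n))$ almost everywhere. Fatou's lemma, followed by $\beta\to0$, gives
$$\int_0^t\!\!\int_\Omega D(f)\le\liminf\int_0^t\!\!\int_\Omega D^n(f_n).\tag{5.2}$$

*Step 2. The equation.* By a diagonal argument, for every integer $\Lambda\ge\Lambda_T$,
$$\chi_n^\Lambda\rightharpoonup\chi_\Lambda,\qquad\chi_n^\Lambda f_n^\sharp\rightharpoonup f_\Lambda\qquad\text{weakly-}*\text{ in }L^\infty.$$
Theorem 1.2 and (2.6) show that $\chi_\Lambda\nearrow1$ and $f_\Lambda\nearrow f^\sharp$ almost everywhere.

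The sequences $\chi_n^\Lambda(Q_n^\pm)^\sharp$ are weakly relatively compact in $L^1_{loc}$. By Egorov's theorem, outside a subset of arbitrarily small measure of any bounded set, the convergences (5.1) are uniform and their limits are bounded. The weak limits are therefore $\chi_\Lambda Q^+(f)^\sharp$ and $f_\Lambda\nu(f)^\sharp$. In particular, these two functions are locally integrable.

We multiply the mild equation for $f_n$ by $\chi_n^\Lambda$ and pass to the limit:
$$f_\Lambda(t)+\int_0^tf_\Lambda\,\nu(f)^\sharp ds=\chi_\Lambda f_{in}+\int_0^t\chi_\Lambda Q^+(f)^\sharp ds\qquad\text{a.e.}\tag{5.3}$$
For almost every ray, $\chi_\Lambda>0$ for some $\Lambda$. As $\chi_\Lambda$ does not depend on time, it follows that $Q^+(f)^\sharp\in L^1(0,T)$ on that ray. Monotone convergence in (5.3) now gives $Q^-(f)^\sharp\in L^1(0,T)$. It also gives (1.5), once we choose the representative of $f$ that is continuous along almost every ray.

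*Step 3. The remaining properties.* The function $y=\chi_\Lambda f^\sharp-f_\Lambda$ satisfies $y(t)=-\int_0^t\nu(f)^\sharp y\,ds$. Thus $|y|$ is nonincreasing, and $y=0$. Since $\langle v\rangle^df_\Lambda\le\Lambda\chi_\Lambda$, we have $\langle v\rangle^df^\sharp\le\Lambda$ wherever $\chi_\Lambda>0$. Moreover, $\int(1-\chi_\Lambda)\,d\mu\le C\Lambda^{-\kappa/2}$. This proves (1.7).

By convexity, $\int f^\sharp(t)(\psi+\log_+f^\sharp(t))\le C$ for almost every $t$. By Fatou's lemma this holds for every $t$. Continuity along rays and Vitali's theorem then give $f\in C([0,T];L^1(\mathcal O))$.

The continuity equation and the conservation of mass and momentum pass to the weak limit, thanks to the bound on the second moments. The energy inequality follows by lower semicontinuity.

For (1.6), average the entropy identity over $[t,t+s]$, keeping only the dissipation on $[0,t]$. Let $n\to\infty$, using (5.2), and then let $s\to0$. At both stages we use the weak lower semicontinuity of the entropy under a bound on the second moments. Since $T$ was arbitrary, the proof is complete. ∎

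## Appendix: The kernels of the particle model

In [1, 2, 4], a ternary collision with central particle $v_1$ is parametrized by $\omega=(\omega_1,\omega_2)\in\mathbb S^{2d-1}$. It is the reflection
$$\mathbf v'=\mathbf v-2(\mathbf v\cdot\mathbf n)\mathbf n,\qquad\mathbf n=\mathbf N/|\mathbf N|,\qquad\mathbf N=(-\omega_1-\omega_2,\omega_1,\omega_2).$$
Up to a constant, the cross-section of [4] with respect to $d\omega$ is
$$r^{\gamma-\vartheta}|\mathbf v\cdot\mathbf N|^\vartheta\,\phi(\omega_1\cdot\omega_2),$$
where $\vartheta\ge0$ and $\phi\ge0$ is bounded. Hard spheres correspond to $\gamma=\vartheta=1$ and $\phi(y)=\frac12(1+y)^{-1/2}$. The symmetric operator is the sum over the three choices of central particle. The operator written in [3] retains only one of these terms, whereas our theorem concerns the sum.

**Proposition A.1.** *Let $0\le\gamma<2$, and suppose that $\phi$ is not almost everywhere zero. Then the symmetric ternary operator satisfies the assumptions of Section 1. So does every binary kernel $|v_1-v_2|^{\gamma_2}b_2$ with integrable angular part and $0\le\gamma_2\le1+\gamma/2$.*

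*Proof of Proposition A.1.* The map $\omega\mapsto\mathbf n$ is a diffeomorphism onto the unit sphere of $\{\sum v_i=0\}$. Put $\mathbf e=(v_i-\bar v)_i/r$. The map $\mathbf n\mapsto\mathbf e-2(\mathbf e\cdot\mathbf n)\mathbf n$ is two-to-one almost everywhere, with Jacobian $2^{2d-1}|\mathbf e\cdot\mathbf n|^{2d-2}$. With respect to $d\sigma$, the kernel is therefore
$$r^\gamma|\mathbf e\cdot\mathbf n|^{\vartheta+2-2d}\,\tilde\phi(\mathbf n),$$
where $\tilde\phi$ is even, bounded and not almost everywhere zero.

This expression is invariant under $\mathbf v\leftrightarrow\mathbf v'$ and under exchange of the two non-central particles. The sum over the central particle thus has all the required symmetries.

The upper bound in (1.3) is immediate in the variable $\omega$. For small $c$, the set $\{\tilde\phi\ge c,\ |\mathbf e\cdot\mathbf n|\ge c\}$ has measure bounded below, uniformly in $\mathbf e$. The same is true of its image in $S(\mathbf v)$, on which the kernel is at least a constant times $r^\gamma$. This gives the lower bound. The binary assertion follows from $r^{\gamma_2}\le1+r^{1+\gamma/2}$. ∎
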